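\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{defn*}{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ee}{\mathbf e}
\newcommand{\hh}{\mathbf h}
\newcommand{\nn}{\mathbf n}
\newcommand{\so}{\mathfrak{so}(n,\CC)}
\newcommand{\SO}{SO(n,\CC)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{Discs with Willmore Energy Less than $4\pi$ are Uniformly Bi-Lipschitz to Minimal Discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

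\begin{abstract}
\emph{By the work of Toro, M\"uller \& \v Sver\'ak and H\'elein, an immersed disc whose second fundamental form is small in $L^2$ is conformally bi-Lipschitz to a flat disc. The corresponding theorem is proved here with the mean curvature in place of the second fundamental form, and minimal discs in place of flat ones.}

\emph{An immersed disc in $\RR^n$ with Willmore energy $4\pi\omega$, $\omega<1$, is conformally bi-Lipschitz to a minimal disc in $\RR^n$, with constant $e^{2\sqrt\omega}(1-\omega)^{-4}$. Nothing is assumed about total curvature, area, multiplicity, codimension or boundary behaviour. The threshold $4\pi$ and the rate $\sqrt\omega$ are sharp, as stereographic projections and perturbations of Enneper's surface show.}

\emph{The proof yields a similarity principle for Cauchy--Riemann systems with square-integrable coefficients. It also shows that every complete, non-compact, simply connected surface of finite Willmore energy is bi-Lipschitz to a complete minimal surface.}
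\end{abstract}

\section{Introduction}

The analysis of surfaces with bounded bending energy depends on estimates of the conformal factor in isothermal coordinates. The standard estimates involve the whole second fundamental form, and they fail when a piece of a minimal surface concentrates at a point, although such a piece carries no Willmore energy. It is therefore natural to ask what the Willmore energy alone says about the conformal factor. The following description of isothermal immersions makes the question precise.

\subsection{Isothermal Immersions}

Write $z=X_1+iX_2$, $\pd=\frac12(\pd_1-i\pd_2)$ and $\db=\frac12(\pd_1+i\pd_2)$. A smooth map $\Psi$ from a domain $\Omega\subset\CC$ to $\RR^n$ is an isothermal immersion with conformal factor $e^f$ if $\pd_j\Psi=e^f\ee_j$, where $\ee_1,\ee_2$ are orthonormal. Its mean curvature vector $\mathbf H$ is given by $\Delta\Psi=2e^{2f}\mathbf H$. Put
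$$
F=2\pd\Psi=e^f\ee,\qquad \ee=\ee_1-i\ee_2,\qquad \hh=e^f\mathbf H .
$$
With the dot product extended bilinearly to $\CC^n$,
\begin{equation}\label{structure}
F\cdot F=0,\qquad \db F=e^f\hh,\qquad \hh\cdot F=0,\qquad e^f=|F|/\sqrt2 ,
\end{equation}
and the Willmore energy is
$$
W(\Psi)=\int|\mathbf H|^2\,dS=\int_\Omega|\hh|^2\,dX .
$$
A round sphere has energy $4\pi$. The immersion is minimal exactly when $F$ is holomorphic. Conversely, if $\Omega$ is simply connected and $F_0$ is holomorphic with $F_0\cdot F_0=0$, then
\begin{equation}\label{weierstrass}
\Psi_0=\re\int F_0\,dz
\end{equation}
is harmonic and conformal, $2\pd\Psi_0=F_0$, and $\Psi_0$ is a minimal immersion where $F_0\neq0$.

The Gauss curvature $K$ and the second fundamental form $\mathbf A$ satisfy
$$
-\Delta f=Ke^{2f},\qquad |\mathbf A|^2=4|\mathbf H|^2-2K,\qquad K\le|\mathbf H|^2 .
$$
So $W$ gives no control of the negative part of $K$. It bounds the positive part in $L^1$, but a solution of Poisson's equation with data in $L^1$ need not be bounded.

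\subsection{H\'elein's Conjecture and Related Results}

Toro \cite{toro} discovered that smallness of $\mathbf A$ in $L^2$ leads to bi-Lipschitz coordinates. M\"uller \& \v Sver\'ak \cite{ms} and H\'elein \cite[Ch.\,5]{helein} showed that isothermal coordinates will do. The optimal hypothesis, which for $n=3$ is the one conjectured by H\'elein, can be found in Kuwert \& Li \cite{kl} and Sch\"atzle \cite[Prop.\,5.1]{schatzle}.

\begin{theorem*}
Let $\gamma_3=8\pi$ and $\gamma_n=4\pi$ for $n\ge4$. If an isothermal immersion of a disc in $\RR^n$ satisfies $\int|\mathbf A|^2dS\le\gamma_n-\delta$, $\delta>0$, there is a harmonic function $f_0$ with $|f-f_0|\le c(n,\delta)$.
\end{theorem*}

Since $f_0$ is harmonic, $e^{f_0}$ is the conformal factor of an immersion into a plane. Plotnikov \& Toland \cite{pt} weakened the hypothesis when $n=3$: it suffices that $\int|K|\,dS\le4\pi-\delta$ and that $\int|\mathbf A|^2dS$ is bounded. Enneper's surface shows that both thresholds for $n=3$ are sharp. For complete surfaces no smallness is needed.

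\begin{theorem*}[M\"uller \& \v Sver\'ak \cite{ms}]
A complete, non-compact, simply connected surface in $\RR^n$ with $\int|\mathbf A|^2dS<\infty$ has an isothermal parameterization by $\CC$ in which $f-m\log(1+|z|)$ is bounded for some integer $m\geq0$.
\end{theorem*}

The known results in which only $W$ is small have other hypotheses that restrict the total curvature. Bi \& Zhou \cite{bz} obtain bi-Lipschitz coordinates when the area ratio is close to one. The $\varepsilon$-regularity theorem of Marque \cite{marque} concerns Willmore immersions of bounded total curvature. There are also stability theorems for particular models: the round sphere in De Lellis \& M\"uller \cite{dlm} and, by a compactness argument, the inverted catenoid, Enneper surface and Chen graph in Lamm \& Nguyen \cite{ln}.

In what follows both displayed theorems are given counterparts in which $|\mathbf A|^2$ is replaced by $|\mathbf H|^2$ and the comparison surface is minimal. The threshold is $W<4\pi$ in every codimension.

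\subsection{Applications}

The following are immediate from Theorem \ref{main} below, in which $L$ denotes the bi-Lipschitz constant.

\emph{In variational problems,} a sequence of isothermal immersions of a disc with bounded area and $W\le4\pi-\delta$ has derivatives bounded in $L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}$, even when its total curvature is unbounded on every open set. See Corollary \ref{cor}.\qed

\emph{In intrinsic geometry,} bi-Lipschitz invariant properties of minimal discs pass to all discs with $W\le4\pi-\delta$, with uniform constants. In particular such a disc is $L$-bi-Lipschitz to a disc of non-positive curvature.\qed

\emph{For closed surfaces,} let a sphere be immersed in $\RR^n$ with energy $4\pi(1+\omega)<8\pi$. It is embedded \cite{ly}, and inversion about one of its points gives an immersion of $\CC$ with energy $4\pi\omega$ and $f$ bounded. By Liouville's theorem the comparison surface is a plane. Hence the oscillation of $f$ is at most $2\log L$, independently of $n$.\qed

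\subsection{Organization of the Paper}

Section \ref{results} contains the statements. Section \ref{frames} is a self-contained proof of Theorems \ref{main} and \ref{similarity}. A free parameter in the equation for $F$ is chosen in Section \ref{choice}, a priori estimates are obtained in Section \ref{estimates}, and bounded holomorphic frames are found by continuation in Section \ref{existence}.

In Section \ref{beyond} these frames are combined with the classification of holomorphic bundles over the plane and the sphere to treat arbitrary finite energy. Section \ref{topology} adapts the estimates of Section \ref{estimates} to surfaces of any genus in $\RR^3$. The examples in Section \ref{examples} show in what sense the results are optimal.

\section{Notation and Main Results}\label{results}

\subsection{Notation}

Throughout, $n\geq3$, $D_r=\{|z|<r\}$, $a\cdot b=\sum a_jb_j$ and $\langle a,b\rangle=a\cdot\bar b$. For a complex square matrix $M$, the operator norm is $\|M\|$, the Hilbert--Schmidt norm is $|M|$, and $\re M=\frac12(M+M^*)$ is the Hermitian part. Let
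\begin{gather*}
\SO=\{G:G^\top G=I,\ \det G=1\},\qquad \so=\{M:M^\top=-M\},\\
a\wedge b=ab^\top-ba^\top,\qquad
\mathcal Cg=\frac1{\pi z}*g ,
\end{gather*}
so that $\db\mathcal Cg=g$. The relation $g_1\asymp g_2$ means that $g_1/g_2$ lies between two positive constants.

\begin{defn*}
A map $\Psi\in W^{1,2}_{\rm loc}(\Omega,\RR^n)$ is \emph{admissible} if $F=2\pd\Psi$ satisfies \eqref{structure} for some $\hh\in L^2(\Omega,\RR^n)$, the derivative being taken in the sense of distributions. Here $e^f$ may vanish. Where it does, and outside $\Omega$, both $\hh$ and $\ee=e^{-f}F$ are taken to be zero. The energy is $W(\Psi)=\int|\hh|^2dX$.
\end{defn*}

Smooth isothermal immersions of finite Willmore energy are admissible, and so are the branched $W^{2,2}$ conformal immersions of \cite{kl} with finite energy.

\subsection{Main Results}

\begin{theorem}\label{main}
Let $\Omega\subset\CC$ be a simply connected domain and let $\Psi:\Omega\to\RR^n$ be admissible, with
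$$
\omega:=\frac{W(\Psi)}{4\pi}<1,\qquad L:=\frac{e^{2\sqrt\omega}}{(1-\omega)^4}.
$$
Then there are a harmonic conformal map $\Psi_0:\Omega\to\RR^n$ and a matrix field $G\in W^{1,2}_{\rm loc}(\CC,\SO)$ such that
\begin{equation}\label{mainframe}
\pd\Psi=G\,\pd\Psi_0,\qquad \|G^{\pm1}\|\le L,\qquad \int_\CC|\nabla G|^2dX\le8L^2\,W(\Psi).
\end{equation}
In particular the conformal factor $e^{f_0}$ of $\Psi_0$ satisfies
\begin{equation}\label{mainbilip}
L^{-1}e^{f_0}\le e^f\le L\,e^{f_0}\quad\text{almost everywhere on }\Omega .
\end{equation}
If $\Psi$ is an immersion, then $\Psi_0$ is a minimal immersion.
\end{theorem}

\begin{remark}
The unitary factor in the polar decomposition of $G$ is a real rotation. So $\pd\Psi$ is obtained from $\pd\Psi_0$ by a field of rotations, up to a pointwise relative error $L-1=O(\sqrt W)$. The power $\frac12$ cannot be improved, and $L$ must grow like a negative power of $1-\omega$ as $\omega\to1$ (Section \ref{examples}). The particular exponent $4$ is not claimed to be optimal.\qed
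\end{remark}

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{main}, $\Psi\in W^{1,\infty}_{\rm loc}\cap W^{2,2}_{\rm loc}$. If $\Omega\ne\CC$, then
$$
e^{f(z)}\le\frac{L^2}{\operatorname{dist}(z,\pd\Omega)}\Big(\frac1\pi\int_\Omega e^{2f}dX\Big)^{1/2}.
$$
If $\Psi$ is an immersion and $\mathbf A_0$ is the second fundamental form of $\Psi_0$, then for every Borel set $E\subset\Omega$
$$
\Big(\int_E|\mathbf A|^2dS\Big)^{1/2}\le L^2\Big(\int_E|\mathbf A_0|^2dS_0\Big)^{1/2}+4L^2\sqrt{W(\Psi)},
$$
and the same holds with the two surfaces interchanged.
\end{corollary}

When the energy is finite but not less than $4\pi$, the conclusion survives with a constant that depends on the surface.

\begin{theorem}\label{finite}
Let $\Psi$ be a smooth immersion in $\RR^n$ of a non-compact, simply connected surface without boundary, with $W(\Psi)<\infty$. Suppose the induced metric $g$ is either complete or conformally equivalent to a disc. Then there is a minimal immersion of the same surface in $\RR^n$ whose induced metric is $e^{2v}g$, with $v$ bounded.
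\end{theorem}

Behind Theorem \ref{main} is a form of the Bers--Vekua similarity principle.

\begin{theorem}\label{similarity}
Let $\Omega\subset\CC$ be open and let $F\in L^2_{\rm loc}(\Omega,\CC^N)$ satisfy
$$
\db F=|F|\,\mathbf b,\qquad\langle\mathbf b,F\rangle=0,\qquad\omega:=\frac1\pi\int_\Omega|\mathbf b|^2dX<1 .
$$
Then $F=GF_0$, where $F_0$ is holomorphic, $\nabla G\in L^2$, and $\|G^{\pm1}\|\le e^{\sqrt\omega}(1-\omega)^{-2}$.
\end{theorem}

\begin{remark}
Without orthogonality the conclusion fails for arbitrarily small $\omega$, as $F=\log(1/|z|)$ on a small disc shows. For scalar equations with $L^2$ coefficients, Baratchart, Borichev \& Chaabi \cite{bbc} obtain a factor $e^s$, $s\in W^{1,2}$, which may be unbounded. For systems, bounded holomorphic frames are known when the coefficient is small in the Lorentz space $L^{2,1}$ \cite{helein}, and under Sharp's $L^{2,1}$ condition on its Hodge decomposition \cite{sharp}. The application to conformal immersions in \cite{sharp} assumes that $\mathbf H\in W^{1,2}$.\qed
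\end{remark}

A surface of positive genus need not be conformally bi-Lipschitz to a minimal one (Section \ref{genus}). In $\RR^3$ it can nevertheless be compared with a metric of non-positive curvature. Since $K\le|\mathbf H|^2$, the next hypothesis is weaker than $W\le4\pi-\delta$.

\begin{theorem}\label{anygenus}
Let $\Sigma$ be a compact, connected, oriented surface with non-empty boundary, smoothly immersed in $\RR^3$ with metric $g$ and Willmore energy $W$. If $\int K^+dS\le4\pi-\delta$, $\delta>0$, there is $v\in\bigcap_{p<\infty}W^{2,p}(\Sigma)$ with
$$
0\le v\le4W/\delta,\qquad v=0\text{ on }\pd\Sigma,
$$
such that $e^{-2v}g$ has non-positive curvature almost everywhere.
\end{theorem}

The bound depends neither on the topology nor on $K^-$. Its proof also recovers the estimates of the conformal factor in \cite{pt}; see Remark \ref{recover}.

\section{Willmore Energy Less than $\boldsymbol{4\pi}$}\label{frames}

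The plan is to write \eqref{structure} as a linear system $\db F=MF$ and to find a bounded, boundedly invertible solution of $\db G=MG$. Then $G^{-1}F$ is holomorphic. For general $M\in L^2$ there is no such $G$, because $1/z$ is not square-integrable. However, $M$ is not determined by $F$. If $\db F=BF$ and $B^*F=0$, then
$$
\db F=(B-\sigma B^*)F\quad\text{for every scalar function }\sigma .
$$
It will be seen that the only quantity which can make $G$ large at a point $x$, apart from $\|M\|_{L^2}$, is the Hermitian part of $M(z)/(z-x)$. This vanishes when $\sigma$ equals
$$
q_x(z):=\frac{z-x}{\bar z-\bar x}.
$$
The main point is that a single $\sigma$ is close enough to $q_x$ for all $x$ at once.

\subsection{Construction of $\boldsymbol\sigma$}\label{choice}

The next lemma uses duality to obtain a uniform bound from data in $L^2$, an idea familiar from Bourgain \& Brezis \cite{bb}.

\begin{lemma}\label{sigma}
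For $0\le h\in L^2(\CC)$ there is a measurable $\sigma:\CC\to\CC$ with $|\sigma|\le1$ and
\begin{equation}\label{sigmabound}
\int_\CC h(z)\,\frac{|\sigma(z)-q_x(z)|}{|z-x|}\,dX\le2\sqrt\pi\,\|h\|_{L^2}\quad\text{for every }x\in\CC .
\end{equation}
\end{lemma}

\begin{proof}
First, for $x\ne x'$,
\begin{equation}\label{twopoint}
\int_\CC\frac{|q_x-q_{x'}|^2}{|z-x||z-x'|}\,dX=8\pi .
\end{equation}
Indeed, the integral is invariant under similarities, so let $x=1$ and $x'=-1$. Then $|q_1-q_{-1}|=4|\im z|/|z^2-1|$. Put $z=\cosh(s+it)$, $s>0$, $0<t<2\pi$. The Jacobian is $|z^2-1|=\sinh^2s+\sin^2t$, and the integral becomes
$$
16\int_0^\infty\!\!\int_0^{2\pi}\frac{\sinh^2s\,\sin^2t}{(\sinh^2s+\sin^2t)^2}\,dt\,ds=16\pi\int_0^\infty\frac{\sinh s}{\cosh^3s}\,ds=8\pi .
$$

Now take points $x_1,\dots,x_m$ and numbers $\mu_j\ge0$ with $\sum\mu_j=1$, and define
$$
w_j(z)=\frac{\mu_j}{|z-x_j|},\qquad\sigma_\mu=\frac{\sum w_jq_{x_j}}{\sum w_j}.
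$$
Then $|\sigma_\mu|\le1$. By the Cauchy--Schwarz inequality and the formula for a variance,
$$
\Big(\sum_jw_j|\sigma_\mu-q_{x_j}|\Big)^2\le\sum_kw_k\sum_jw_j|\sigma_\mu-q_{x_j}|^2=\frac12\sum_{j,k}w_jw_k|q_{x_j}-q_{x_k}|^2 .
$$
By \eqref{twopoint} the right side has integral at most $4\pi$. Hence
\begin{equation}\label{averaged}
\sum_j\mu_j\int_\CC h\,\frac{|\sigma_\mu-q_{x_j}|}{|z-x_j|}\,dX\le c:=2\sqrt\pi\,\|h\|_{L^2}.
\end{equation}

Let $\mathcal B$ be the closed unit ball of $L^\infty(\CC)$ with the weak$^*$ topology. Let $J_{x,k}(\sigma)$ be the integral in \eqref{sigmabound} restricted to $1/k<|z-x|<k$. Each $J_{x,k}$ is finite, convex and lower semicontinuous on the compact set $\mathcal B$. It therefore suffices to show that any finite number of the inequalities $J_{x,k}\le c$ can be satisfied together.

For such a finite family the set
$$
\mathcal K=\big\{t\in\RR^m:\text{ for some }\sigma\in\mathcal B,\ J_{x_j,k_j}(\sigma)\le t_j\text{ for all }j\big\}
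$$
is closed and convex. If $(c,\dots,c)\notin\mathcal K$, there is $\mu\neq0$ with $\mu\cdot t>c\sum\mu_j$ for all $t\in\mathcal K$. Since $\mathcal K$ is preserved when a coordinate is increased, every $\mu_j\ge0$. After normalization of $\mu$ this contradicts \eqref{averaged}.
\end{proof}

For $M\in L^2(\CC,\CC^{N\times N})$ let
$$
\omega(M)=\frac1\pi\int_\CC\|M\|^2dX,\qquad
\kappa(M)=\sup_{x\in\CC}\frac1\pi\int_\CC\Big\|\re\frac{M(z)}{z-x}\Big\|\,dX,
$$
and let $\Lambda(M)=e^{\kappa(M)}(1-\omega(M))^{-2}$ when $\omega(M)<1$. None of these quantities increases when $M$ is multiplied by a function with values in $[0,1]$, is convolved with a probability density, or is replaced by $-M^\top$.

\begin{lemma}\label{nilpotent}
Let $B\in L^2(\CC,\CC^{N\times N})$ with $B^2=0$. There is $\sigma$ with $|\sigma|\le1$ such that $M=B-\sigma B^*$ satisfies $\|M\|=\|B\|$ pointwise and $\kappa(M)\le\sqrt{\omega(B)}$.
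\end{lemma}

\begin{proof}
The ranges of $B$ and $B^*$ are orthogonal, and each of the two matrices vanishes on the orthogonal complement of the range of the other. Hence
$$
\|\alpha B+\beta B^*\|=\max\{|\alpha|,|\beta|\}\,\|B\|,\qquad\alpha,\beta\in\CC .
$$
So $\|M\|=\|B\|$ whenever $|\sigma|\leq 1$. With $\zeta=z-x$ and $\beta=1/\bar\zeta-\sigma/\zeta=(q_x-\sigma)/\zeta$,
$$
\re(M/\zeta)=\tfrac12(\bar\beta B+\beta B^*),\qquad\|\re(M/\zeta)\|=\frac{\|B\|\,|\sigma-q_x|}{2|z-x|}.
$$
Lemma \ref{sigma} with $h=\|B\|$ gives $\kappa(M)\le(2\pi)^{-1}\,2\sqrt\pi\,\sqrt{\pi\omega(B)}$, as required.
\end{proof}

\subsection{Estimates of Solutions of $\boldsymbol{\db v=Mv}$}\label{estimates}

As in Topping's proof of Wente's inequality \cite{topping}, an isoperimetric inequality will be applied on the level curves of a Green function. Here only the anti-holomorphic part of the energy is available, and the following lemma shows that this is enough for a one-sided bound.

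\begin{lemma}\label{ode}
Let $y$ be locally absolutely continuous on $(-\infty,T)$, $T\le\infty$, with $y(-\infty)=0$. Suppose that $a,\ell\ge0$ are measurable and
\begin{equation}\label{odehyp}
y'\le2\ell(a-\ell),\qquad\ell^2\ge y(1-y),\qquad\int a^2dt\le2\omega .
\end{equation}
\begin{itemize}
\item[(a)] If $\omega<1$, then $\int y^+dt\le-2\log(1-\omega)$.
\item[(b)] If $y\le1-\eta$ for some $\eta>0$, then $\int y^+dt\le2\omega/\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b(t)=\frac12\int_{-\infty}^ta^2\le\omega$ and $p=b-y$. Then $p(-\infty)=0$ and $p'\ge2(\ell-a/2)^2$. So $p$ is non-negative and non-decreasing, and
\begin{equation}\label{odemain}
y(1-y)\le\ell^2\le2(\ell-a/2)^2+a^2/2\le p'+b' .
\end{equation}
Where $y>0$ one has $p<\omega$. Hence each of $p'$ and $b'$ has integral at most $\omega$ over $\{y>0\}$, which proves (b).

If $\omega<1$, then $1-y=1-b+p\ge\max\{1-b,\,1-\omega+p\}>0$. By \eqref{odemain},
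$$
\int y^+dt\le\int\frac{b'\,dt}{1-b}+\int_{\{p<\omega\}}\frac{p'\,dt}{1-\omega+p}\le-2\log(1-\omega).\qedhere
$$
\end{proof}

\begin{lemma}\label{apriori}
Let $M$ be smooth and compactly supported, with $\omega(M)<1$. If $v:\CC\to\CC^N\setminus\{0\}$ is smooth, $\db v=Mv$, and $v\to v_\infty\ne0$ at infinity, then $|v|\le\Lambda(M)|v_\infty|$ on $\CC$.
\end{lemma}

\begin{proof}
Fix $x$ and write $z-x=\zeta=e^{t+i\theta}$, so that $\pd_t+i\pd_\theta=2\bar\zeta\db$ and $dt\,d\theta=|\zeta|^{-2}dX$. Let $\av$ denote the mean over $\theta$. Put $v=e^wu$ with $w$ real and $|u|=1$, and put $\widetilde M=2\bar\zeta M$. Then
\begin{equation}\label{polar}
(w_t+iw_\theta)u+u_t+iu_\theta=\widetilde Mu .
\end{equation}
Note that $\langle u_t,u\rangle$ is imaginary and $\langle iu_\theta,u\rangle$ is real. With $\perp$ denoting the component orthogonal to $\CC u$, define
$$
y=\av\langle iu_\theta,u\rangle,\qquad\ell^2=\av|u_\theta^\perp|^2,\qquad a^2=\av\|\widetilde M\|^2 .
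$$
The real part of the inner product of \eqref{polar} with $u$ gives
$$
\frac d{dt}\av w=-y+\av\langle(\re\widetilde M)u,u\rangle .
$$
Since $|\zeta|^{-2}\widetilde M=2M/\zeta$, integration over $t\in\RR$ yields
\begin{equation}\label{logv}
\log|v(x)|-\log|v_\infty|\le\int y^+dt+\kappa(M).
\end{equation}
By Lemma \ref{ode}(a) it remains to verify \eqref{odehyp}. Clearly $y(-\infty)=0$ and $\int a^2dt=2\omega(M)$.

Integration by parts in $\theta$ shows that
$$
y'=2\av\re\langle iu_\theta,u_t\rangle=2\av\re\langle iu_\theta^\perp,u_t^\perp\rangle .
$$
By \eqref{polar}, $u_t^\perp=(\widetilde Mu)^\perp-iu_\theta^\perp$. Hence $y'\le2\ell a-2\ell^2$.

Finally fix $t$. Choose a real periodic function $\phi$ with $\phi_\theta=\langle iu_\theta,u\rangle-y$, and let $\hat u=e^{i\phi}u=\sum_{k\in\mathbb Z}c_ke^{ik\theta}$. Then $\langle i\hat u_\theta,\hat u\rangle=y$ for every $\theta$, and so
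$$
\ell^2+y^2=\av|\hat u_\theta|^2=\sum k^2|c_k|^2\ge-\sum k|c_k|^2=y .
$$
Thus \eqref{odehyp} holds, and the result follows from \eqref{logv}.
\end{proof}

\subsection{Existence of Bounded Frames}\label{existence}

Applied directly to \eqref{structure}, the preceding estimate would not reach $W<4\pi$. The right constant appears in the spin representation, as it does in B\"ar's eigenvalue bounds for submanifolds \cite{bar}.

Fix Hermitian $N\times N$ matrices $\gamma_1,\dots,\gamma_n$, for some $N$, with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}I$. For $a\in\CC^n$ and $M\in\so$ put
$$
\gamma(a)=\sum a_j\gamma_j,\qquad\rho(M)=\frac14\sum M_{jk}\gamma_j\gamma_k .
$$
Then
\begin{equation}\label{clifford}
\begin{gathered}
\gamma(a)\gamma(b)+\gamma(b)\gamma(a)=2(a\cdot b)I,\qquad|\gamma(a)|^2=N|a|^2,\qquad\rho(M)^*=\rho(M^*),\\
\rho(a\wedge b)=\tfrac14[\gamma(a),\gamma(b)],\qquad[\rho(M),\gamma(a)]=\gamma(Ma).
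\end{gathered}
\end{equation}

\begin{lemma}\label{frame}
Let $M$ be a square-integrable matrix field on $\CC$. In each of the following cases $\db G=MG$ has an invertible solution $G\in W^{1,2}_{\rm loc}(\CC)$ with $\|G^{\pm1}\|\le\Lambda$ and $\int|\nabla G|^2dX\le4\Lambda^2\int|M|^2dX$.
\begin{itemize}
\item[(a)] $\omega(M)<1$ and $\Lambda=\Lambda(M)<\infty$.
\item[(b)] $M$ has values in $\so$, $\omega(\rho(M))<1$ and $\Lambda=\Lambda(\rho(M))^2<\infty$.
\end{itemize}
In case (b), $G$ has values in $\SO$.
\end{lemma}

\begin{proof}
In the first two steps $M$ is smooth and compactly supported.

\textbf{Step 1. Continuation in Case (a).}
The operator $Tv=\mathcal C(Mv)$ is compact on the space of continuous functions on $\CC\cup\{\infty\}$. The set $\mathcal S$ of $s\in[0,1]$ for which $1-sT$ is invertible is open and contains $0$.

For $s\in\mathcal S$ let $G_s=(1-sT)^{-1}I$. Then $G_s$ is smooth, $\db G_s=sMG_s$ and $G_s(\infty)=I$. By Liouville's theorem $\det G_s=\exp(s\,\mathcal C\operatorname{tr}M)\ne0$. The transposed inverse of $G_s$ satisfies the same equation with $-M^\top$ in place of $M$. So Lemma \ref{apriori} gives $\|G_s^{\pm1}\|\le\Lambda(M)$.

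Suppose $s_k\in\mathcal S$ and $s_k\to s$. By compactness of $T$, a subsequence of $G_{s_k}$ converges uniformly to an invertible solution $G_s$. If $v=sTv$, then $G_s^{-1}v$ is entire and vanishes at infinity, whence $v=0$. By the Fredholm alternative $s\in\mathcal S$. Therefore $\mathcal S=[0,1]$, and $G=G_1$ satisfies $\|G^{\pm1}\|\le\Lambda(M)$.

\textbf{Step 2. Case (b).}
Step 1 gives $S$ with $\db S=\rho(M)S$, $S(\infty)=I$ and $\|S^{\pm1}\|\le\Lambda(\rho(M))$. For $a\in\CC^n$, the matrix $Y=S\gamma(a)S^{-1}$ satisfies $\db Y=[\rho(M),Y]$.

By \eqref{clifford}, the map $[\rho(M),\cdot\,]$ and its adjoint preserve $\gamma(\CC^n)$. Hence the component $Y'$ of $Y$ orthogonal to $\gamma(\CC^n)$ satisfies the same equation as $Y$. Then $S^{-1}Y'S$ is entire and vanishes at infinity, so $Y'=0$. Consequently
$$
S\gamma(a)S^{-1}=\gamma(Ga),\qquad a\in\CC^n,
$$
defines a smooth matrix field $G$ with $G(\infty)=I$ and, by \eqref{clifford}, $\db G=MG$. Squaring gives $Ga\cdot Ga=a\cdot a$, so $G\in\SO$ by continuity. Taking Hilbert--Schmidt norms gives $\|G\|\le\|S\|\,\|S^{-1}\|\le\Lambda$, and $G^{-1}=G^\top$ has the same norm.

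\textbf{Step 3. Approximation.}
In both cases $G-I=\mathcal C(MG)$, and so
$$
\int|\nabla G|^2dX=4\int|\db G|^2dX\le4\Lambda^2\int|M|^2dX .
$$
For general $M$, truncation and mollification give smooth, compactly supported $M_k\to M$ in $L^2$ for which the constants are no larger. A subsequence of the corresponding $G_k$ converges weakly in $W^{1,2}_{\rm loc}$ and almost everywhere. The limit has all the stated properties.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{similarity}}

Let $G$ be as in Lemma \ref{frame}, and let $F\in L^2_{\rm loc}(\Omega)$ satisfy $\db F=MF$. Since $G^{-1}\in L^\infty\cap W^{1,2}_{\rm loc}$ and $\db F\in L^1_{\rm loc}$, the product rule is justified by mollifying $G^{-1}$. It gives
\begin{equation}\label{holomorphic}
\db(G^{-1}F)=-G^{-1}MF+G^{-1}MF=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{similarity}]
Let $B=\mathbf bF^*/|F|$, with $B=0$ where $F=0$ and outside $\Omega$. Then $BF=\db F$, $B^*F=0$, $B^2=0$ and $\|B\|\le|\mathbf b|$. Now apply Lemma \ref{nilpotent}, Lemma \ref{frame}(a) and \eqref{holomorphic}.
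\end{proof}

The next lemma holds for any finite energy.

\begin{lemma}\label{coefficient}
If $\Psi$ is admissible, there is $M\in L^2(\CC,\so)$ with $\db F=MF$ on $\Omega$ and
$$
|M|^2\le2|\hh|^2,\qquad\|\rho(M)\|\le\tfrac12|\hh|,\qquad\kappa(\rho(M))\le\sqrt{W(\Psi)/4\pi}.
$$
\end{lemma}

\begin{proof}
For $|\sigma|\le1$ let
$$
M=\tfrac12\,\hh\wedge(\bar\ee+\sigma\ee).
$$
Where $F\neq0$ one has $\ee\cdot\ee=0$, $\ee\cdot\bar\ee=2$ and $\hh\cdot\ee=\hh\cdot\bar\ee=0$. Hence $MF=e^f\hh=\db F$ and $|M|^2=(1+|\sigma|^2)|\hh|^2$.

By \eqref{clifford}, $\rho(M)=B-\sigma B^*$ with $B=\frac14\gamma(\hh)\gamma(\bar\ee)$. The matrix $\gamma(\hh)$ anticommutes with $\gamma(\ee)$ and $\gamma(\bar\ee)$, and $\gamma(\bar\ee)^2=0$. Therefore
$$
B^2=0,\qquad B^*B+BB^*=\tfrac1{16}|\hh|^2\,2(\ee\cdot\bar\ee)I=\tfrac14|\hh|^2I .
$$
So $\|B\|\le\frac12|\hh|$ and $\omega(B)\le W(\Psi)/4\pi$. Choose $\sigma$ by Lemma \ref{nilpotent}.
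\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $M$ in Lemma \ref{coefficient}, $\omega(\rho(M))\le\omega$ and $\Lambda(\rho(M))^2\le L$. Let $G$ be given by Lemma \ref{frame}(b). By \eqref{holomorphic}, $F_0=G^{-1}F$ is holomorphic, and $F_0\cdot F_0=0$ because $G\in\SO$. Define $\Psi_0$ by \eqref{weierstrass}. Then \eqref{mainframe} holds, and \eqref{mainbilip} follows. If $\Psi$ is an immersion, \eqref{mainbilip} shows that $F_0$ has no zeros.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The regularity follows from $F=GF_0$. The first inequality follows from \eqref{mainbilip} and the sub-mean-value property of $|F_0|^2$.

For an immersion, $e^f|\mathbf A|=\sqrt2\,|(\nabla F)^\perp|/|F|$, where $\perp$ denotes the component orthogonal to $\CC F$, and likewise for $F_0$. Since $G$ maps $\CC F_0$ onto $\CC F$,
$$
|(\nabla F)^\perp|\le L|(\nabla F_0)^\perp|+|\nabla G||F_0|,\quad\text{whence}\quad e^f|\mathbf A|\le L^2e^{f_0}|\mathbf A_0|+\sqrt2L|\nabla G| .
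$$
Now use \eqref{mainframe}. The reverse inequality follows in the same way from $F_0=G^\top F$.
\end{proof}

\section{Beyond $\boldsymbol{4\pi}$}\label{beyond}

When $W$ is only finite, bounded frames exist locally on the Riemann sphere and define a holomorphic bundle, which may be non-trivial. It will be shown that this changes $|F|$ only by an integer power of $1+|z|$, and that completeness allows the power to be removed.

\subsection{Preliminaries on Null Maps}

Two classical results are needed. By Grauert's theorem \cite{grauert}, every holomorphic principal $\SO$-bundle over $\CC$ is trivial. By Grothendieck's theorem \cite{groth}, every such bundle over the Riemann sphere reduces to a maximal torus. In terms of transition functions, if $E=\{|z|>R\}$, every holomorphic map $E\to\SO$ has the form
\begin{equation}\label{birkhoff}
T_\infty\,\lambda\,T_0 .
\end{equation}
Here all three factors have values in $\SO$, $T_0$ is entire, $T_\infty$ is holomorphic on $E\cup\{\infty\}$, and the entries of $\lambda$ are polynomials in $z$ and $1/z$.

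A \emph{null map} is an entire function $P:\CC\to\CC^n\setminus\{0\}$ with $P\cdot P=0$.

\begin{lemma}\label{null}
Let $P$ be a null map.
\begin{itemize}
\item[(a)] There is a null map $Q$ with $|Q|\asymp(1+|z|)^2|P|$.
\item[(b)] If the values of $P$ do not lie in one complex line through $0$, there is a null map $Q$ with $|Q|\asymp(1+|z|)^{-m}|P|$, where $m=2$ if $n=3$ and $m=1$ if $n\ge4$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a\ne b$ in $\CC$, and let $\xi,\eta$ be null vectors with $\xi\cdot\eta=1$. Write $P=(P\cdot\eta)\xi+(P\cdot\xi)\eta+P_1$, so that $P_1\cdot\xi=P_1\cdot\eta=0$, and put
$$
\widetilde P=\frac{z-a}{z-b}\,(P\cdot\eta)\,\xi+\frac{z-b}{z-a}\,(P\cdot\xi)\,\eta+P_1 .
$$
Away from $a$ and $b$, $\widetilde P$ is holomorphic, null and non-zero, and $|\widetilde P|/|P|\to1$ at infinity. Its order $j$ at $a$ is
$$
j=\begin{cases}-1&\text{if }P(a)\cdot\xi\ne0,\\ \phantom{-}0&\text{if }P(a)\cdot\xi=0\text{ and }P(a)\notin\CC\xi,\\ \phantom{-}1&\text{if }P(a)\in\CC\xi .\end{cases}
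$$
Indeed, in the second case $P_1(a)\ne0$. In the third, $P_1(a)=0$ and $P(a)\cdot\eta\ne0$, so the identity $2(P\cdot\xi)(P\cdot\eta)=-P_1\cdot P_1$ shows that $P\cdot\xi$ vanishes at least to second order. The order $k$ at $b$ is determined in the same way by $P(b)$ and $\eta$. Therefore
$$
Q=(z-a)^{-j}(z-b)^{-k}\widetilde P
$$
is a null map with $|Q|\asymp(1+|z|)^{-j-k}|P|$.

The null cone is irreducible and spans $\CC^n$, so it is not covered by finitely many hyperplanes. Hence $\xi$ and $\eta$ can be chosen with $j=k=-1$, which proves (a).

For (b), choose $a,b$ with $P(a)$ and $P(b)$ linearly independent, and let $\xi=P(a)$. If $n=3$, independent null vectors have non-zero product, so $\eta$ can be taken in $\CC P(b)$. Then $j=k=1$.

If $n\ge4$, the hyperplane $\{\eta:\eta\cdot P(b)=0\}$ is the direct sum of $\CC P(b)$ and a non-degenerate subspace of dimension $n-2\ge2$. It is therefore spanned by null vectors outside $\CC P(b)$. Since $\xi\notin\CC P(b)$, one of these has non-zero product with $\xi$. Taking a multiple of it as $\eta$ gives $j=1$, $k=0$.
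\end{proof}

\subsection{Proof of Theorem \ref{finite}}

By uniformization, $\Psi$ may be taken to be isothermal on $\Omega=D_1$, or isothermal and complete on $\Omega=\CC$. In view of \eqref{weierstrass}, it suffices to find a holomorphic $F_0$ on $\Omega$ with $F_0\cdot F_0=0$ and $|F_0|\asymp|F|$.

\textbf{Step 1. A Locally Bounded Frame.}
Let $M$ be given by Lemma \ref{coefficient}. If $\int_E|\hh|^2dX<4\pi$, Lemma \ref{frame}(b) applied to $\chi_EM$ gives a bounded $G_E:\CC\to\SO$ with $\db G_E=\chi_EMG_E$.

Cover $\CC$ by open discs $E_j$ with this property. The maps $G_{E_j}^{-1}G_{E_k}$ are holomorphic on the overlaps and form a cocycle. By Grauert's theorem they equal $T_jT_k^{-1}$ for holomorphic $T_j:E_j\to\SO$. So $G=G_{E_j}T_j$ is a well-defined, locally bounded solution of $\db G=MG$ on $\CC$, and $G^{-1}F$ is holomorphic and null on $\Omega$.

If $\Omega=D_1$, take $F_0=G^{-1}F$. From now on $\Omega=\CC$.

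\textbf{Step 2. Behaviour at Infinity.}
Let $E=\{|z|>R\}$ with $R$ large, and factorize the holomorphic map $G_E^{-1}G$ as in \eqref{birkhoff}. The function $\lambda T_0G^{-1}F$ is meromorphic on $\CC$, with no zero or pole except possibly at $0$. It therefore equals $z^{-d}P$ for an integer $d$ and a null map $P$. Thus
\begin{equation}\label{atinfinity}
F=z^{-d}\,G_ET_\infty P\ \text{ on }E,\qquad\text{and so}\qquad|F|\asymp(1+|z|)^{-d}|P|\ \text{ on }\CC .
\end{equation}

If $n=3$, then $d$ is even. To see this, note that the non-zero null vectors in $\CC^3$ form a copy of $(0,\infty)\times SO(3)$, whose fundamental group $\mathbb Z_2$ is generated by the loop $\theta\mapsto e^{i\theta}\xi$. Since $M$ is locally bounded, $G_E$ is continuous on $\CC$. So $F$, $P$ and $G_E$ extend continuously inside the circle $|z|=2R$, and $T_\infty$ extends outside it. By \eqref{atinfinity} the loop $e^{-id\theta}\xi$ is contractible.

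\textbf{Step 3. Use of Completeness.}
Suppose $|F|\asymp(1+|z|)^{-d}|P|$ for an integer $d>0$ and a null map $P$. Then the values of $P$ do not lie in one line.

Otherwise $P=e^\varphi\xi$ with $\varphi$ entire, and the metric $|e^\varphi||dz|$ is complete. A primitive of $e^\varphi$ is then a covering map of $\CC$, hence affine, and $\varphi$ is constant. Completeness now forces $d=1$.

In the coordinates $z=e^{t+i\theta}$, $t>0$, this means that $|\nabla\Psi|\asymp1$, and $\Delta\Psi\in L^2$ because $W<\infty$. The translates $\Psi(t+k,\theta)-\Psi(k,0)$ are bounded in $W^{2,2}_{\rm loc}$. A subsequence converges in $W^{1,2}_{\rm loc}$, as $k\to\infty$, to a harmonic conformal map of the whole cylinder whose gradient is bounded above and below. By Liouville's theorem this gradient is constant. The $\theta$-derivative vanishes by periodicity, and then the $t$-derivative vanishes by conformality, a contradiction.

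\textbf{Step 4. Removal of the Power.}
Lemma \ref{null}(a) replaces $d$ by $d+2$ in the relation $|F|\asymp(1+|z|)^{-d}|P|$, so it may be assumed that $d\ge0$. As long as $d>0$, Step 3 and Lemma \ref{null}(b) replace $d$ by $d-m$. Since $d$ is even when $n=3$, this ends with $d=0$. The resulting null map is the required $F_0$.\qed

\section{Surfaces of Arbitrary Genus in $\boldsymbol{\RR^3}$}\label{topology}

Let $\Sigma$ be a compact, connected Riemann surface with smooth non-empty boundary, and let $\nn:\Sigma\to\mathbb S^2$ be smooth. In oriented isothermal coordinates put $\Phi=\nn\cdot(\pd_1\nn\times\pd_2\nn)$ and
$$
W(\nn)=\frac14\int_\Sigma|\pd_1\nn+\pd_2\nn\times\nn|^2dX=\int_\Sigma\Big(\frac14|\nabla\nn|^2+\frac12\Phi\Big)dX .
$$
Both $\Phi\,dX$ and $W(\nn)$ are independent of the coordinates. If $\nn$ is the Gauss map of an immersion, then $\Phi\,dX=K\,dS$ and $W(\nn)$ is the Willmore energy.

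\begin{lemma}\label{wente}
Suppose $\int\Phi^+dX\le4\pi-\delta$, $\delta>0$, and let $-\Delta f=\Phi$ in $\Sigma$, $f=0$ on $\pd\Sigma$. Then $f\le4W(\nn)/\delta$.
\end{lemma}

\begin{proof}
Fix an interior point $x$, and let $\tau\le0$ solve $\Delta\tau=2\pi\delta_x$, $\tau=0$ on $\pd\Sigma$. Then
$$
f(x)=2\int_{-\infty}^0y\,dt,\qquad\text{where}\quad y(t)=\frac1{4\pi}\int_{\{\tau<t\}}\Phi\,dX\le1-\frac\delta{4\pi}.
$$
Since $\tau$ has finitely many critical points, $y$ is locally absolutely continuous. Near a regular level curve, $t=\tau$ and its local harmonic conjugate $\theta$ are isothermal coordinates, and the level curve has total $\theta$-length $2\pi$. With $\av$ denoting the mean over it, let
$$
\ell^2=\tfrac14\av|\nn_\theta|^2,\qquad a^2=\tfrac14\av|\nn_t+\nn_\theta\times\nn|^2 .
$$
Then $\int a^2dt=W(\nn)/2\pi$ and
$$
y'=\tfrac12\av\big\{(\nn_t+\nn_\theta\times\nn)\cdot(\nn_\theta\times\nn)-|\nn_\theta|^2\big\}\le2\ell(a-\ell).
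$$

It remains to show that $\ell^2\ge y(1-y)$. The degree of $\nn$ on $\{\tau<t\}$ is an integer-valued function on $\mathbb S^2$ with mean $y$. Its total variation is at most the length of the image of the level curve, which is at most $4\pi\ell$. Let $4\pi s_k$ be the area of the set where the degree is at least $k$. The coarea formula and the isoperimetric inequality on $\mathbb S^2$ give
$$
\ell\ge\sum_{k\in\mathbb Z}\sqrt{s_k(1-s_k)},\qquad\text{while}\qquad y=\sum_{k\ge1}s_k-\sum_{k\le0}(1-s_k).
$$
Let $\psi$ be the $1$-periodic extension of $\sqrt{s(1-s)}$ from $[0,1]$. It is subadditive, being an increasing concave function of $\operatorname{dist}(s,\mathbb Z)$ which vanishes at $0$. Hence $\ell\ge\psi(y)$, and $\psi(y)^2\ge y(1-y)$.

Now apply Lemma \ref{ode}(b) with $\omega=W(\nn)/4\pi$ and $\eta=\delta/4\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anygenus}]
Let $v$ minimize $\int(\frac12|\nabla v|^2-Kv)\,dS$ among non-negative functions in $W^{1,2}_0(\Sigma)$. By the regularity theory of the obstacle problem \cite[Ch.\,IV]{ks}, $v\in W^{2,p}(\Sigma)$ for all finite $p$, and $-\Delta_gv\ge K$ with equality on $\{v>0\}$. So the curvature $e^{2v}(K+\Delta_gv)$ of $e^{-2v}g$ is non-positive.

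On $\{v>0\}$ the function $v$ is smooth. If $\varepsilon>0$ is a regular value, Lemma \ref{wente} applies to $v-\varepsilon$ on each component of $\{v\ge\varepsilon\}$. Thus $v\le\varepsilon+4W/\delta$. By Sard's theorem $\varepsilon$ can be taken arbitrarily small.
\end{proof}

\begin{remark}\label{recover}
Suppose $\int|\Phi|\,dX\le4\pi-\delta$, as in \cite{pt}. Lemma \ref{wente}, applied to $\nn$ and to $-\nn$, gives
$$
\|f\|_{L^\infty}\le\frac2\delta\int|\nabla\nn|^2dX,\qquad\int|\nabla f|^2dX=\int f\,\Phi\,dX\le\frac{8\pi}\delta\int|\nabla\nn|^2dX .
$$
So the bounds on $f$ obtained there for the disc hold on every $\Sigma$, with the same constants for all $\Sigma$.\qed
\end{remark}

\section{Examples}\label{examples}

\subsection{Stereographic Projections}

The inverse stereographic projection of $D_R$ has
$$
e^f=\frac2{1+|z|^2},\qquad\omega=\frac W{4\pi}=\frac{R^2}{1+R^2}.
$$
Suppose \eqref{mainbilip} holds for some minimal immersion and some constant $L$. Since $f_0$ is subharmonic, the maximum principle gives $2\le2L^2/(1+R^2)$, that is,
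$$
L\ge(1-\omega)^{-1/2}.
$$
For $R=\infty$ the energy is $4\pi$ and no minimal immersion has a comparable conformal factor. So the threshold in Theorem \ref{main} is sharp for every $n$, completeness cannot be dropped from Theorem \ref{finite} when the conformal type is $\CC$, and the bound in that theorem cannot depend on $W$ alone.

Similarly $F=(1,\bar z)/(1+|z|^2)$ satisfies the equations of Theorem \ref{similarity} on $\CC$ with $\omega=1$. Since $F\to0$ at infinity, the conclusion of that theorem fails.

\subsection{Perturbations of Enneper's Surface}

This example shows that $L-1$ cannot be $o(\sqrt W)$. Let $U\ge0$ be smooth, radial, not identically zero, and supported in $1<|z|<2$. For small $\varepsilon>0$ the contraction principle gives smooth solutions of
$$
\alpha=1+\varepsilon\,\mathcal C(U\bar\beta),\qquad\beta=z-\varepsilon\,\mathcal C(U\bar\alpha),
$$
with $\alpha-1$ and $\beta-z$ uniformly $O(\varepsilon)$ on $\CC$. Let $F=(\alpha^2-\beta^2,\,i(\alpha^2+\beta^2),\,2\alpha\beta)$. Then $F\cdot F=0$, and
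$$
\db F=2\varepsilon U\big(\alpha\bar\beta+\bar\alpha\beta,\ i(\alpha\bar\beta-\bar\alpha\beta),\ |\beta|^2-|\alpha|^2\big)
$$
is real. Hence $\Psi_\varepsilon=\re\int F\,dz$ is a well-defined isothermal immersion of $\CC$. (This is the spinor representation; see \cite{taimanov}.) It is Enneper's surface when $\varepsilon=0$, and
$$
e^f=|\alpha|^2+|\beta|^2,\qquad W(\Psi_\varepsilon)=4\varepsilon^2\int U^2dX .
$$
With $z=re^{i\theta}$, one has $\mathcal CU=2z^{-1}\int_0^rUs\,ds$ and $\mathcal C(U\bar z)=2z^{-2}\int_0^rUs^3ds$. Therefore, uniformly on $D_3$,
$$
e^{2f}=(1+r^2)^2-8\varepsilon\phi+O(\varepsilon^2),\qquad\phi=(1+r^2)\cos2\theta\int_0^rU(s)\Big(1-\frac{s^2}{r^2}\Big)s\,ds .
$$
The function $\phi$ vanishes on $D_1$ but not identically on $D_3$. So it has positive distance in $L^\infty(D_3)$ from the polynomials in $X_1,X_2$ of degree at most four.

If \eqref{mainbilip} holds on $\CC$, then $F_0$ is a polynomial of degree at most two, and $e^{2f_0}$ is one of those polynomials. Hence $L-1\ge c\,\varepsilon=c'\sqrt{W(\Psi_\varepsilon)}$ for small $\varepsilon$, with $c,c'>0$.

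\subsection{Remark on Theorem \ref{finite}}\label{genus}

Simple connectivity cannot be omitted. Invert a closed embedded surface of positive genus in $\RR^3$ about one of its points. The result is complete and has finite Willmore energy, and $e^f\asymp|z|^{-2}$ in a coordinate $z$ centred at the puncture.

Suppose $\Psi_0$ is a conformal minimal immersion with comparable conformal factor. Then $F_0\,dz$ has a double pole at the puncture, with zero residue because there is no other pole. So $\Psi_0=\re(\xi/z)+O(1)$ for a null vector $\xi\ne0$. The component of $\Psi_0$ orthogonal to $\re\xi$ and $\im\xi$ is bounded and harmonic, hence constant. Thus $\Psi_0$ maps conformally into a plane and defines a meromorphic function with a single simple pole. This is impossible in positive genus.

\end{document}
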